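\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{\bf The Cram\'er transform and optimal quantitative Helly theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a convex body $K$ be the intersection of finitely many closed convex sets in $\R^n$. We prove that at most $2n$ of these sets have an intersection $P$ with
$$|P|\ls(15\sqrt n)^n|K|\qquad\text{and}\qquad P-z\subseteq 12n\big((K-z)\cap(z-K)\big)$$
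for some $z\in K$. Both estimates are optimal apart from the values $15$ and $12$. The first one determines the exponent in the quantitative Helly theorem of B\'ar\'any, Katchalski and Pach. The proof selects the sets by maximizing a determinant divided by the Laplace transform of the uniform measure on $K$. The method also gives the optimal exponent for log-concave functions, and the conjectured order $\sqrt n$ for the diameter if $(2+\varepsilon)n$ sets are allowed.
\end{abstract}

\section{Introduction}

Let $C_1,\ldots,C_N$ be closed convex sets in $\R^n$, $n\gr2$, whose intersection $K$ is a convex body. For $\sigma\subseteq\{1,\ldots,N\}$ we write
$$K_\sigma=\bigcap_{j\in\sigma}C_j.$$
A quantitative Helly theorem asserts that $K_\sigma$ is not much larger than $K$ for some small set $\sigma$. The half-spaces that define a cube show that $2n$ indices may be needed just to make $K_\sigma$ bounded. B\'ar\'any, Katchalski and Pach \cite{BKP} proved in 1982 that $2n$ indices are enough to control the volume or the diameter, up to a factor that depends only on $n$. The survey of B\'ar\'any and Kalai \cite{BK} describes the subject that grew out of their work.

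The first part of this article concerns volume. Let $v(n)$ be the smallest constant such that one can always find $\sigma$ with $\#\sigma\ls2n$ and $|K_\sigma|\ls v(n)|K|$. It was shown in \cite{BKP} that $v(n)\ls n^{2n^2}$, and a bound of the form $n^{cn}$ was conjectured. Nasz\'odi \cite{Naszodi} confirmed this with $v(n)\ls(Cn)^{2n}$, and observed that the exponent cannot be smaller than $n/2$. Brazitikos \cite{Bra-volume} improved the upper bound, and to our knowledge the best estimates so far are
\begin{equation}\label{eq:known}
(cn)^{n/2}\ls v(n)\ls(Cn)^{3n/2}.
\end{equation}
Better factors were available for larger subfamilies: $(Cn)^n$ with $O(n)$ sets \cite{Bra-volume}, and $(Cn)^{n/2}$ with $O(n^2)$ sets (see \cite{FGM} for the intermediate range).

Ivanov and Nasz\'odi \cite{IN-homothet} introduced a related problem, in which one asks for an inclusion $K_\sigma-z\subseteq\lambda(z-K)$ with $\#\sigma\ls2n$. They obtained $\lambda=O(n^3)$. Almendra-Hern\'andez, Ambrus and Kendall \cite{AAK} reduced this to $O(n^2)$, and their argument also recovers the upper bound in \eqref{eq:known}. Our main result settles both problems, with the same subfamily.

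\begin{theorem}\label{th:main}
Let $C_1,\ldots,C_N$ be closed convex sets in $\R^n$ whose intersection $K$ is a convex body. There exist $\sigma$ with $\#\sigma\ls2n$ and $z\in\inte(K)$ such that
\begin{enumerate}
\item[{\rm(i)}] $|K_\sigma|\ls(15\sqrt n)^n|K|$,
\item[{\rm(ii)}] $K_\sigma-z\subseteq12n\big((K-z)\cap(z-K)\big)$,
\item[{\rm(iii)}] $\diam(K_\sigma)\ls16n\diam(K)$.
\end{enumerate}
In particular, $v(n)^{1/n}$ is of order $\sqrt n$.
\end{theorem}

As in \cite{Naszodi}, we enclose $K_\sigma$ in a simplex. We choose affine functions $\ell_1,\ldots,\ell_n$, each of them non-negative on one of the sets $C_j$, and we use $n$ further sets to bound $g=\ell_1+\cdots+\ell_n$ from above. The gradients of the $\ell_i$ should have a large determinant, while $\max_Kg$ should be small. In \cite{Naszodi,Bra-volume,IN-homothet,AAK} a center is fixed first, the gradients are chosen with the determinant in mind, and $\max_Kg$ is estimated afterwards. The asymmetry of $K$ may then cost a factor $n$ in every direction.

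To avoid this loss we use tools that also appear in the work of Brazitikos, Giannopoulos and Pafis \cite{BGP}. They study the half-space depth of a log-concave measure $\mu$ by passing from half-spaces to exponential moments, and working with the logarithmic Laplace transform $\Lambda_\mu$ and the Cram\'er transform $\Lambda_\mu^*$. We make a similar passage for the half-space $\{g\ls\max_Kg\}$ and the uniform probability measure $\mu_K$ on $K$. That is, we maximize
\begin{equation}\label{eq:J}
J(\ell_1,\ldots,\ell_n)=\frac{|\det(\nabla\ell_1,\ldots,\nabla\ell_n)|}{\int e^{\ell_1+\cdots+\ell_n}\,d\mu_K}.
\end{equation}
The logarithm of the denominator equals $\max_z\{g(z)-\Lambda^*_{\mu_K}(z)\}$. Thus the center $z$ is free to move, and the Cram\'er transform is the price for moving it. Seen from the optimal center, every available half-space can be added to $g$ at a bounded cost, however asymmetric $K$ is (Lemma~\ref{lem:step}). Exponential tilts of $\mu_K$ were used earlier by Klartag \cite{Klartag} for the slicing problem, and $\Lambda^*_{\mu_K}$ is the entropic barrier of Bubeck and Eldan \cite{BE}.

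Theorem~\ref{th:main} is proved in Section~\ref{sec:volume}, where we also treat log-concave functions. For these, Ivanov and Nasz\'odi \cite{IN-functional} proved a Helly theorem with $2n+1$ functions and a factor $n^{O(n)}$. We obtain the optimal exponent.

\begin{theorem}\label{th:functional}
Let $f_1,\ldots,f_N:\R^n\to[0,\infty)$ be log-concave, and assume that $f=\min_jf_j$ has finite positive integral. There exists $\sigma$ with $\#\sigma\ls2n+1$ such that
$$\int_{\R^n}\min_{j\in\sigma}f_j(x)\,dx\ls(Cn)^{n/2}\int_{\R^n}f(x)\,dx,$$
where $C>0$ is an absolute constant.
\end{theorem}

The second part of the article concerns the diameter. B\'ar\'any, Katchalski and Pach conjectured that $\diam(K_\sigma)\ls C\sqrt n\diam(K)$ for some $\sigma$ with $\#\sigma\ls2n$. The best earlier factors that we know of are $2n^2$ with $2n$ sets \cite{AAK} and $Cn^{3/2}$ with $O(n)$ sets \cite{Bra-diameter}. Theorem~\ref{th:main}\,(iii) improves on both. We do not prove the conjecture for exactly $2n$ sets, but in Section~\ref{sec:diameter} we reach the conjectured order with $(2+\varepsilon)n$ sets, for every fixed $\varepsilon>0$.

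\begin{theorem}\label{th:diameter}
Under the assumptions of Theorem~$\ref{th:main}$, for every integer $1\ls k\ls n$ there exists $\sigma$ with $\#\sigma\ls2n+k$ such that
$$\diam(K_\sigma)\ls C(n/k)^2\sqrt n\,\diam(K),$$
where $C>0$ is an absolute constant.
\end{theorem}

For the proof we add $k$ functions to a maximizer of \eqref{eq:J}, so that the zonotope generated by all the gradients contains a large ball. Adding one vector at a time under the control of a potential follows the spirit of Batson, Spielman and Srivastava \cite{BSS}. The idea of certifying an inclusion in a zonotope through the volume of a Minkowski difference is, to our knowledge, due to Reis and Rothvoss \cite{RR}.

By polarity, the diameter estimates yield quantitative versions of Steinitz's theorem. Here too the order $n^{-1/2}$ was conjectured in \cite{BKP} for $2n$ vertices, and Ivanov and Nasz\'odi \cite{IN-Steinitz} obtained a radius of order $n^{-2}$.

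\begin{corollary}\label{cor:steinitz}
Let $Q\subset\R^n$ be a polytope that contains the Euclidean unit ball $B_2^n$. There are at most $2n$ vertices of $Q$ whose convex hull contains $\frac1{32n}B_2^n$. For every $1\ls k\ls n$ there are at most $2n+k$ vertices of $Q$ whose convex hull contains $c(k/n)^2n^{-1/2}B_2^n$, where $c>0$ is an absolute constant.
\end{corollary}

Section~\ref{sec:lower} recalls the examples that give the matching lower bounds.

\section{Notation and auxiliary facts}\label{sec:notation}

The symbol $|\cdot|$ stands for both the Euclidean norm and the volume, and $\omega_n=|B_2^n|$. The orthogonal projection onto a subspace $F$ is $P_F$. Absolute positive constants are denoted by $c,C$ and may differ between occurrences.

\smallskip

\noindent{\bf 2.1. Convex bodies.} A convex body is a compact convex set with interior points. The polar of a set $A$ is $A^\circ=\{a:\langle a,x\rangle\ls1\text{ for all }x\in A\}$. Helly's theorem states that a finite family of convex sets in $\R^n$ with empty intersection has a subfamily of at most $n+1$ sets with empty intersection.

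By John's theorem, every convex body has an affine image $K\supseteq B_2^n$ for which there are unit vectors $u_r\in K^\circ$ and weights $c_r>0$ with
\begin{equation}\label{eq:john}
\sum_rc_ru_r=0,\qquad\sum_rc_r\,u_r\otimes u_r={\rm Id}.
\end{equation}
Taking traces gives $\sum_rc_r|P_Fu_r|^2=\dim F$ for every subspace $F$. In particular, $\sum_rc_r=n$.

We shall need three more classical facts, for which see \cite{Schneider}. First, the volume of a zonotope is
\begin{equation}\label{eq:zonotope}
\Big|\sum_{i=1}^m[0,a_i]\Big|=\sum_{\#\tau=n}|\det(a_i)_{i\in\tau}|.
\end{equation}
Second, let $D$ be a convex body with surface area $S(D)$. The function $p_D(a)=|D+[0,a]|-|D|$ is a norm, namely the support function of the projection body of $D$. By Cauchy's formula its average on the unit sphere is $\frac{\omega_{n-1}}{n\omega_n}S(D)$. Since $\omega_{n-1}/\omega_n\gr\sqrt{n/(2\pi)}$, we get
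\begin{equation}\label{eq:cauchy}
\max_{a\in B_2^n}p_D(a)\gr\frac{S(D)}{3\sqrt n}.
\end{equation}
Third, the inner parallel bodies $D_{-t}=\{x:x+tB_2^n\subseteq D\}$, $t\gr0$, have volume continuous in $t$, and they satisfy
\begin{equation}\label{eq:inner}
(D_{-t})_{-s}=D_{-(t+s)},\qquad|D_{-s}|\gr|D|-sS(D).
\end{equation}

\smallskip

\noindent{\bf 2.2. Exponential tilts.} The logarithmic Laplace transform and the Cram\'er transform of a probability measure $\mu$ are
$$\Lambda_\mu(\xi)=\ln\int e^{\langle\xi,x\rangle}d\mu(x),\qquad\Lambda^*_\mu(z)=\sup_\xi\{\langle\xi,z\rangle-\Lambda_\mu(\xi)\}.$$
Let $K$ be a convex body. For an affine function $g$ we set
$$I(g)=\int e^g\,d\mu_K=\exp\big(g(0)+\Lambda_{\mu_K}(\nabla g)\big).$$
The probability measure $d\nu_g=I(g)^{-1}e^g\,d\mu_K$ is log-concave. Its barycenter $z(g)=\nabla\Lambda_{\mu_K}(\nabla g)$ lies in the interior of $K$.

The estimates in the next lemma are standard. Part (a) is a special case of Fradelizi's inequality \cite{Fradelizi}, which states that a log-concave function $f$ on $\R^n$ with finite positive integral and barycenter $x_0$ satisfies
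\begin{equation}\label{eq:fradelizi}
\sup f\ls e^nf(x_0).
\end{equation}

\begin{lemma}\label{lem:tilt}
Let $g$ be an affine function and let $M=\max_Kg$.
\begin{enumerate}
\item[{\rm(a)}] We have $M\ls g(z(g))+n$.
\item[{\rm(b)}] If $g\gr0$ on $K$, then $M\ls2\ln I(g)+2n\ln2$.
\item[{\rm(c)}] If $\ell$ is affine, $\ell\gr0$ on $K$ and $\ell(z(g))=\frac12$, then $I(g+\ell)\ls2I(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:fradelizi} to $e^g\mathbf 1_K$. For (b), choose $x_0\in K$ with $g(x_0)=M$. The set $\frac12(x_0+K)\subseteq K$ has $\mu_K$-measure $2^{-n}$, and $g\gr M/2$ on it. Hence $I(g)\gr2^{-n}e^{M/2}$.

Part (c) is clear if $\ell$ is constant. Otherwise, the function $T(s)=\nu_g(\{\ell>s\})$ is log-concave on $[0,\infty)$, with $T(0)=1$ and
$$\int_0^\infty T(s)\,ds=\ell(z(g))=\frac12=\int_0^\infty e^{-2s}\,ds.$$
The function $\ln T(s)+2s$ is concave and vanishes at $0$. Together with the equality of the integrals, this gives $s_0\in[0,\infty)$ such that $T(s)\gr e^{-2s}$ for $s<s_0$ and $T(s)\ls e^{-2s}$ for $s>s_0$. Therefore $\int_0^\infty(e^s-e^{s_0})(T(s)-e^{-2s})\,ds\ls0$, and
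$$\frac{I(g+\ell)}{I(g)}=\int e^\ell\,d\nu_g=1+\int_0^\infty e^sT(s)\,ds\ls1+\int_0^\infty e^{-s}\,ds=2,$$
as claimed.
\end{proof}

\smallskip

\noindent{\bf 2.3. Admissible functions.} From now on $K=\bigcap_jC_j$ is as in Theorem~\ref{th:main}. We call an affine function \emph{admissible} if it is non-negative on at least one of the sets $C_j$. Admissible functions are non-negative on $K$. They form a closed set $\mathcal L$, which is invariant under multiplication by positive scalars.

\begin{lemma}\label{lem:helly}
Let $\ell_1,\ldots,\ell_m\in\mathcal L$, and assume that $g=\ell_1+\cdots+\ell_m$ satisfies $g\ls M$ on $K$. There exists $\sigma$ with $\#\sigma\ls m+n$ such that
$$K_\sigma\subseteq\{x:\ell_1(x)\gr0,\ldots,\ell_m(x)\gr0,\ g(x)\ls M\}.$$
\end{lemma}

\begin{proof}
The convex sets $C_1,\ldots,C_N$ and $\{g>M\}$ have no common point. By Helly's theorem, at most $n+1$ of them have no common point, and $\{g>M\}$ is among these because $K\neq\emptyset$. So $g\ls M$ on the intersection of at most $n$ of the sets $C_j$. For each $i$ we add one set on which $\ell_i\gr0$.
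\end{proof}

The next lemma is the common step of all our arguments. We shall apply it with three different seminorms.

\begin{lemma}\label{lem:step}
For every affine function $g$ and every seminorm $p$ on $\R^n$ there exists $\ell\in\mathcal L$ such that
$$I(g+\ell)\ls2I(g)\qquad\text{and}\qquad p(\nabla\ell)=\tfrac12\max\{p(a):a\in(K-z(g))^\circ\}.$$
\end{lemma}

\begin{proof}
The point $z=z(g)$ is interior to every $C_j$. Hence the sets $(C_j-z)^\circ$ are compact, and by the bipolar theorem the convex hull of their union is $(K-z)^\circ$. Since $p$ is convex, its maximum on $(K-z)^\circ$ is attained at a point $a$ of some $(C_j-z)^\circ$. The function $\ell(x)=\frac12(1-\langle a,x-z\rangle)$ is non-negative on this $C_j$, and it satisfies $\ell(z)=\frac12$ and $\nabla\ell=-a/2$. The bound on $I(g+\ell)$ is Lemma~\ref{lem:tilt}\,(c).
\end{proof}

\section{Upper bound for the volume}\label{sec:volume}

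We begin with convex sets, for which everything follows from two properties of the functional $J$ of \eqref{eq:J}. The case of log-concave functions is then reduced to that of a single level set.

\subsection{Convex sets}

The lower bound below is a Dvoretzky--Rogers selection in which the center is updated after each step.

\begin{proposition}\label{prop:lower-J}
The functional $J$ attains its maximum $J^*$ on $\mathcal L^n$, and
$$J^*\gr\frac{n!}{(4n)^n}\cdot\frac{\omega_n}{|K|}.$$
\end{proposition}

\begin{proof}
Let $b$ be the barycenter of $K$, and choose $\rho>0$ with $b+\rho B_2^n\subseteq K$. Every $\ell\in\mathcal L$ satisfies $\rho|\nabla\ell|\ls\ell(b)$. The inequalities of Hadamard and Jensen give
$$J(\ell_1,\ldots,\ell_n)\ls\rho^{-n}\prod_{i=1}^n\ell_i(b)e^{-\ell_i(b)}.$$
So the continuous function $J$ tends to $0$ at infinity on the closed set $\mathcal L^n$, and it attains its maximum.

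The product $J^*|K|$ does not change if we apply an invertible affine map to all the sets $C_j$. We may therefore assume that $K\supseteq B_2^n$ and that \eqref{eq:john} holds. Then $|K|\gr\omega_n$, and it is enough to show that $J^*\gr n!/(4n)^n$.

Suppose that $0\ls i<n$ and that $\ell_1,\ldots,\ell_i\in\mathcal L$ have been chosen, with linearly independent gradients. Let $g$ be their sum (with $g=0$ if $i=0$) and let $z=z(g)$. Let $F$ be the orthogonal complement of their gradients. Since $z\in\inte(K)$, the numbers $s_r=1-\langle u_r,z\rangle$ are positive, and $u_r/s_r\in(K-z)^\circ$. By \eqref{eq:john},
$$\sum_rc_rs_r=n\qquad\text{and}\qquad\sum_rc_r|P_Fu_r|\gr\sum_rc_r|P_Fu_r|^2=n-i.$$
Hence $|P_F(u_r/s_r)|\gr(n-i)/n$ for some $r$. Lemma~\ref{lem:step}, applied with $p(a)=|P_Fa|$, provides $\ell_{i+1}\in\mathcal L$ such that
$$I(g+\ell_{i+1})\ls2I(g)\qquad\text{and}\qquad|P_F\nabla\ell_{i+1}|\gr\frac{n-i}{2n}.$$
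After $n$ steps we have $I(\ell_1+\cdots+\ell_n)\ls2^n$ and $|\det(\nabla\ell_1,\ldots,\nabla\ell_n)|\gr n!/(2n)^n$, which proves the claim.
\end{proof}

\begin{proposition}\label{prop:extremal}
Let $(\ell_1,\ldots,\ell_n)\in\mathcal L^n$ be a maximizer of $J$. Set $a_i=\nabla\ell_i$, $g=\ell_1+\cdots+\ell_n$ and $z=z(g)$. Then:
\begin{enumerate}
\item[{\rm(a)}] $|\det(a_1,\ldots,a_n)|\gr J^*$;
\item[{\rm(b)}] $g(z)=n$, and $0\ls g\ls2n$ on $K$;
\item[{\rm(c)}] $(K-z)^\circ\subseteq4\sum_{i=1}^n[-a_i,a_i]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $g\gr0$ on $K$, we have $I(g)\gr1$, and this gives (a). In particular, $a_1,\ldots,a_n$ is a basis of $\R^n$.

We may multiply all the $\ell_i$ by the same $s>0$, so the function $n\ln s-\ln I(sg)$ is maximal at $s=1$. Its derivative at this point is $n-\int g\,d\nu_g=n-g(z)$. Thus $g(z)=n$, and (b) follows from Lemma~\ref{lem:tilt}\,(a).

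For (c), fix $i$ and define a seminorm by $p(\sum_jt_ja_j)=|t_i|$. Let $\ell$ be the function given by Lemma~\ref{lem:step} for $g$ and $p$, and replace $\ell_i$ by $\ell$. The numerator of $J$ is multiplied by $p(\nabla\ell)$. Because $\ell_i\gr0$ on $K$, the new denominator satisfies
$$I(g-\ell_i+\ell)\ls I(g+\ell)\ls2I(g).$$
Maximality forces $p(\nabla\ell)\ls2$, that is, $p\ls4$ on $(K-z)^\circ$. This holds for every $i$, which proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:main}$]
We keep the notation of Proposition~\ref{prop:extremal}. By Lemma~\ref{lem:helly} there exists $\sigma$ with $\#\sigma\ls2n$ such that $K_\sigma$ is contained in the simplex
$$\Delta=\{x:\ell_1(x)\gr0,\ldots,\ell_n(x)\gr0,\ g(x)\ls2n\}.$$
Proposition~\ref{prop:extremal}\,(a) and Proposition~\ref{prop:lower-J} show that
$$|\Delta|=\frac{(2n)^n}{n!\,|\det(a_1,\ldots,a_n)|}\ls\frac{(8n^2)^n}{(n!)^2\,\omega_n}\,|K|.$$
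By Stirling's formula, $(n!)^2\gr2\pi n(n/e)^{2n}$ and $\omega_n^{-1}\ls2\sqrt{\pi n}\,(n/(2\pi e))^{n/2}$. Since $8e^2/\sqrt{2\pi e}<15$, we obtain (i).

Next, let $x,y\in\Delta$ and $a\in(K-z)^\circ$. From Proposition~\ref{prop:extremal}\,(c) we get
\begin{equation}\label{eq:width}
|\langle a,x-y\rangle|\ls4\sum_{i=1}^n|\ell_i(x)-\ell_i(y)|\ls4\big(g(x)+g(y)\big).
\end{equation}
For $y=z$ the right-hand side is at most $12n$. By the bipolar theorem, both $x-z$ and $z-x$ belong to $12n(K-z)$, which is (ii). Finally, $(K-z)^\circ$ contains every vector of length $1/\diam(K)$, and the right-hand side of \eqref{eq:width} never exceeds $16n$. This gives (iii).
\end{proof}

\begin{remark}
The center that we found satisfies $\Lambda^*_{\mu_K}(z)=g(z)-\ln I(g)\ls n$. So it belongs to the level set $\{\Lambda^*_{\mu_K}\ls n\}$, which is the body $B_n(\mu_K)$ of \cite{BGP}. It depends on the sets $C_j$ and not only on $K$.
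\end{remark}

\subsection{Log-concave functions}

\begin{proof}[Proof of Theorem~$\ref{th:functional}$]
Let $x_0$ be the barycenter of $f$. It is an interior point of $\{f>0\}$, and after multiplying all the functions by a constant we may assume that $f(x_0)=1$. Set $\psi_j=-\ln f_j$ and $\psi=\max_j\psi_j$. Then $\psi_j(x_0)\ls0$ for all $j$, and $\psi\gr-n$ by \eqref{eq:fradelizi}.

Consider the convex sets $C_j=\{\psi_j\ls n\}$ and their intersection $K=\{\psi\ls n\}$. We have $x_0\in\inte(K)$ and $|K|\ls e^n\int f$, so $K$ is bounded. As $K$ has interior points, the closures of the $C_j$ intersect in the closure of $K$. We apply Propositions~\ref{prop:lower-J} and \ref{prop:extremal} to these closures. This gives affine functions $\ell_1,\ldots,\ell_n$ and indices $j(1),\ldots,j(n)$ such that $\ell_i\gr0$ on $C_{j(i)}$, the sum $g=\sum_i\ell_i$ satisfies $0\ls g\ls2n$ on $K$, and
\begin{equation}\label{eq:det}
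|\det(\nabla\ell_1,\ldots,\nabla\ell_n)|^{-1}\ls(Cn)^{n/2}|K|.
\end{equation}

We first check that $g\ls2\psi+4n$ on $\R^n$. On $K$ this follows from $g\ls2n$ and $\psi\gr-n$. If $\psi(x)=tn$ with $1<t<\infty$, then $x_0+(x-x_0)/t\in K$ by convexity. Since $g(x_0)\gr0$, it follows that $g(x)\ls2nt=2\psi(x)$.

Consequently, the convex sets $\{x:2\psi_j(x)+4n<g(x)\}$ have empty intersection. By Helly's theorem, at most $n+1$ of them already have empty intersection. Let $\sigma$ consist of their indices together with $j(1),\ldots,j(n)$, and set $\psi_\sigma=\max_{j\in\sigma}\psi_j$. Then $\#\sigma\ls2n+1$ and $g\ls2\psi_\sigma+4n$ on $\R^n$.

Now fix $x$ with $\psi_\sigma(x)<\infty$, and let $t=\max\{1,\psi_\sigma(x)/n\}$. The point $x_0+(x-x_0)/t$ lies in every $C_{j(i)}$, and hence $\ell_i(x)\gr-(t-1)\ell_i(x_0)$. Therefore
$$\sum_{i=1}^n|\ell_i(x)|\ls g(x)+2(t-1)g(x_0)\ls2\psi_\sigma(x)+4nt.$$
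If $t>1$, the last expression equals $6\psi_\sigma(x)$. If $t=1$, it equals $2(\psi_\sigma(x)+2n)$, which must then be non-negative. In both cases $\sum_i|\ell_i(x)|\ls6(\psi_\sigma(x)+2n)$. We conclude that
$$\int_{\R^n}e^{-\psi_\sigma(x)}dx\ls e^{2n}\int_{\R^n}\exp\Big(-\frac16\sum_{i=1}^n|\ell_i(x)|\Big)dx=\frac{(12e^2)^n}{|\det(\nabla\ell_1,\ldots,\nabla\ell_n)|}.$$
The theorem follows from \eqref{eq:det} and the bound $|K|\ls e^n\int f$.
\end{proof}

\section{Upper bound for the diameter}\label{sec:diameter}

For the proof of Theorem~\ref{th:diameter} we may assume that $\diam(K)=1$. Then $B_2^n\subseteq(K-z)^\circ$ for every $z\in K$. Given $\lambda>0$, we associate with every convex body $Z$ the quantity
$$G(Z)=\max_{t\gr0}e^{\lambda t}|Z_{-t}|\gr|Z|.$$
If $G(Z)$ is much larger than $|Z|$, then $Z$ contains a large ball. The next lemma shows that one admissible function is enough to increase $G$ substantially.

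\begin{lemma}\label{lem:growth}
For every convex body $Z$ and every affine function $g$ there exists $\ell\in\mathcal L$ such that
$$I(g+\ell)\ls2I(g)\qquad\text{and}\qquad G(Z+[0,\nabla\ell])\gr\frac{\lambda}{6\sqrt n}\,G(Z).$$
\end{lemma}

\begin{proof}
Let $t$ attain the maximum that defines $G(Z)$, and set $D=Z_{-t}$. This is a convex body. By \eqref{eq:inner} and the choice of $t$,
$$e^{\lambda s}\big(|D|-sS(D)\big)\ls e^{\lambda s}|D_{-s}|\ls|D|$$
for all $s>0$. Letting $s\to0$ we find that $S(D)\gr\lambda|D|$. We apply Lemma~\ref{lem:step} with the norm $p_D$. In view of \eqref{eq:cauchy}, we obtain $\ell\in\mathcal L$ with $I(g+\ell)\ls2I(g)$ and
$$|D+[0,\nabla\ell]|\gr p_D(\nabla\ell)\gr\frac{S(D)}{6\sqrt n}\gr\frac{\lambda}{6\sqrt n}|D|.$$
It remains to note that $(Z+[0,\nabla\ell])_{-t}\supseteq D+[0,\nabla\ell]$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:diameter}$]
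Set $\lambda=24e^2n^{3/2}/k$. We start with a maximizer $(\ell_1,\ldots,\ell_n)$ of $J$, and for $m\gr n$ we write
$$g_m=\sum_{i=1}^m\ell_i,\qquad Z^{(m)}=\sum_{i=1}^m[0,\nabla\ell_i].$$
Here $\ell_{m+1}$ is obtained by applying Lemma~\ref{lem:growth} to $Z^{(m)}$ and $g_m$. The ratio $G(Z^{(m)})/I(g_m)$ is at least $J^*$ when $m=n$, and each step multiplies it by at least $\lambda/(12\sqrt n)=2e^2n/k$. Thus $Z=Z^{(n+k)}$ and $g=g_{n+k}$ satisfy
\begin{equation}\label{eq:G-large}
G(Z)\gr(2e^2n/k)^kJ^*I(g).
\end{equation}

On the other hand, all the $\ell_i$ are non-negative on $K$. So, for every $n$-element set $\tau\subseteq\{1,\ldots,n+k\}$,
$$|\det(\nabla\ell_i)_{i\in\tau}|\ls J^*I\Big(\sum_{i\in\tau}\ell_i\Big)\ls J^*I(g).$$
Summing over $\tau$ and using \eqref{eq:zonotope}, we get
\begin{equation}\label{eq:Z-small}
|Z|\ls\binom{n+k}{k}J^*I(g)\ls(2en/k)^kJ^*I(g).
\end{equation}
By \eqref{eq:G-large} and \eqref{eq:Z-small} we have $G(Z)\gr e^k|Z|$. If $t$ attains the maximum in $G(Z)$, then $\lambda t\gr k$ and $Z_{-t}\neq\emptyset$. Hence $Z$ contains a ball of radius $k/\lambda$. Comparing widths, we obtain
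\begin{equation}\label{eq:ell-one}
\sum_{i=1}^{n+k}|\langle\nabla\ell_i,w\rangle|\gr\frac{2k}{\lambda}|w|\qquad\text{for all }w\in\R^n.
\end{equation}

Proposition~\ref{prop:extremal}\,(b) gives $I(g_n)\ls e^{2n}$, so that $I(g)\ls2^ke^{2n}$. By Lemma~\ref{lem:tilt}\,(b), we have $g\ls4n+4n\ln2\ls7n$ on $K$. Lemma~\ref{lem:helly} now provides $\sigma$ with $\#\sigma\ls2n+k$ such that, on $K_\sigma$, every $\ell_i$ is non-negative and $g\ls7n$. For $x,y\in K_\sigma$, inequality \eqref{eq:ell-one} yields
$$\frac{2k}{\lambda}|x-y|\ls\sum_{i=1}^{n+k}|\ell_i(x)-\ell_i(y)|\ls g(x)+g(y)\ls14n.$$
Therefore $\diam(K_\sigma)\ls7n\lambda/k=168e^2(n/k)^2\sqrt n$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:steinitz}$]
Let $v_1,\ldots,v_N$ be the vertices of $Q$, and set $C_j=\{x:\langle x,v_j\rangle\ls1\}$. Then $K=Q^\circ\subseteq B_2^n$ is a convex body that contains the origin, and $\diam(K)\ls2$. Suppose that $\diam(K_\sigma)\ls R$. Then $K_\sigma\subseteq RB_2^n$, and hence
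$$\conv\big(\{0\}\cup\{v_j:j\in\sigma\}\big)=K_\sigma^\circ\supseteq R^{-1}B_2^n.$$
The origin is an interior point of this polytope, so it can be omitted from the convex hull. Theorem~\ref{th:main}\,(iii) gives $R=32n$ with $\#\sigma\ls2n$, and Theorem~\ref{th:diameter} gives $R=2C(n/k)^2\sqrt n$ with $\#\sigma\ls2n+k$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

The examples in this section are known (see \cite{Naszodi,IN-homothet}), and we include them for completeness. If $K$ is a simplex, then $K-z\subseteq\lambda(z-K)$ forces $\lambda\gr n$. Indeed, some barycentric coordinate of $z$ is at most $1/(n+1)$, and it suffices to test the inclusion at the corresponding vertex. Since $K\subseteq K_\sigma$, the order $n$ in Theorem~\ref{th:main}\,(ii) is optimal. For the volume and the diameter one uses half-spaces tangent to the ball.

\begin{proposition}\label{prop:example}
There is a finite family of half-spaces in $\R^n$ whose intersection $K$ is a convex body, and such that
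$$|K_\sigma|\gr(cn)^{n/2}|K|\qquad\text{and}\qquad\diam(K_\sigma)\gr c\sqrt n\,\diam(K)$$
whenever $\#\sigma\ls3n$.
\end{proposition}

\begin{proof}
Let $u_1,\ldots,u_N$ be a $\frac12$-net of the unit sphere, and set $C_j=\{x:\langle x,u_j\rangle\ls1\}$. Then $B_2^n\subseteq K\subseteq2B_2^n$. Let $\#\sigma=m\ls3n$, and let $A$ be the $m\times n$ matrix with rows $u_j$, $j\in\sigma$. Clearly $K_\sigma\supseteq A^{-1}([-1,1]^m)$. If $A$ has rank less than $n$, this set has infinite volume and infinite diameter.

Otherwise we use Vaaler's theorem \cite{Vaaler}: every section of $[-1,1]^m$ by an $n$-dimensional linear subspace has volume at least $2^n$. The matrix $A^{T}A$ has trace $m$, so $\det(A^{T}A)\ls(m/n)^n\ls3^n$. It follows that $|K_\sigma|\gr(2/\sqrt3)^n\gr1$, and the isodiametric inequality gives $\diam(K_\sigma)\gr2\omega_n^{-1/n}$. Both claims now follow from $K\subseteq2B_2^n$ and $\omega_n^{1/n}\ls C/\sqrt n$.
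\end{proof}

Proposition~\ref{prop:example} shows that the exponent $n/2$ is optimal in Theorem~\ref{th:main}\,(i) and, by taking indicator functions, in Theorem~\ref{th:functional}. It also shows that Theorem~\ref{th:diameter} has the optimal order when $k$ is proportional to $n$. For the diameter with exactly $2n$ sets, the best factor lies between $c\sqrt n$ and $16n$, and we leave its order open.

\end{document}
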